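\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\av}{\mathbb{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Beyond the sixth moment]{Beyond the sixth moment:\\ A sieve approach to discrete restriction for monomial curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

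\begin{abstract}
We prove the discrete restriction conjecture for the curve $(n,n^k)$ in $L^r(\T^2)$ for every $k\geq3$ and every $r\leq 56/9$, with a loss of a power of $\log N$. The range known before was $r\leq 6$, which is also the limit of decoupling. For $k=3$, where the problem is Bourgain's conjecture on Strichartz estimates for the periodic Airy equation, we also obtain the conjectured exponent for $r\geq 88/9$, in place of $r\geq10$. The proof applies a sieve to the Fourier support of a square function.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Square function estimates imply decoupling, decoupling implies discrete restriction, and discrete restriction implies bounds for the number of solutions of Diophantine systems. Building on \cite{GGPRY}, Biggs, Brandes and Hughes \cite{BBH} asked how closely these statements are tied together, and used a counting argument to prove $L^4$ square function estimates for planar polynomial curves over local fields. Their basic examples are the curves
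\[
\gamma(T):=(T,T^k),\qquad k\geq 3.
\]
For these curves, arithmetic is expected to give more than any decoupling inequality can.

To be precise, for a complex sequence $\ba=(a_n)_{|n|\leq N}$ put
\[
E\ba(\bx):=\sum_{|n|\leq N}a_n\,e(\gamma(n)\cdot\bx)\qquad(\bx\in\T^2),
\]
where $e(t)=e^{2\pi it}$. Let $K_{k,r}(N)$ be the least constant such that $\|E\ba\|_{L^r(\T^2)}\leq K_{k,r}(N)\|\ba\|_2$ for all $\ba$. The discrete restriction conjecture predicts that
\begin{equation}\label{conj}
K_{k,r}(N)\ll_{k,r,\epsilon}N^\epsilon\big(1+N^{\frac12-\frac{k+1}{r}}\big).
\end{equation}
In particular, no power of $N$ should be lost for $r\leq 2k+2$. When $k=3$, the function $E\ba$ solves the Airy equation, and \eqref{conj} goes back to Bourgain's 1993 work on the periodic KdV equation \cite{Bou}.

Bourgain proved \eqref{conj} for $k=3$ and $r\leq6$, and the same range for every $k$ follows from decoupling \cite{BD}. A short arc of $\gamma$ away from the origin resembles a parabola, so $\ell^2$ decoupling fails for every $r>6$. The parabola itself has $K_{2,6}(N)\asymp(\log N)^{1/6}$ \cite{Bou,DFGGL,LY} and loses a power of $N$ as soon as $r>6$. An argument that passes the sixth moment must therefore tell the integer points of $\gamma$ apart from those of a parabola.

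For $k=3$ and large $r$, the conjecture was proved for $r\geq14$ by Hu and Li \cite{HL}, for $r\geq12$ by Lai and Ding \cite{LD}, and for $r\geq10$ by Hughes and Wooley \cite{HW}. Wooley \cite{Woo} reached $r\geq 9$ for the single sequence $a_n=1$. Inside the interval $6<r<10$, Lai and Wu \cite{LW} recently improved on interpolation by showing that $K_{3,8}(N)^8\ll N^{1/2-1/47500+\epsilon}$. To our knowledge, \eqref{conj} has not been established at any point of this interval, nor for any $k\geq3$ and any $r$ with $6<r\leq 2k+2$.

\subsection{An indication of the results}

Our principal result passes the sixth moment in every degree.

\begin{theorem}\label{thm:sub}
Let $k\geq3$. There is a constant $C$, depending only on $k$, such that for $2\leq r\leq 56/9$, all $N\geq3$ and all $\ba$,
\[
\Big\|\sum_{|n|\leq N}a_ne(nx_1+n^kx_2)\Big\|_{L^r(\T^2)}\leq C(\log N)^C\|\ba\|_2 .
\]
\end{theorem}

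For the cubic curve we also move the other end of the interval.

\begin{theorem}\label{thm:super}
For $r\geq56/9$ and $\epsilon>0$ we have
\[
K_{3,r}(N)^r\ll_{r,\epsilon}N^\epsilon\big(N^{\frac r4-\frac{14}9}+N^{\frac r2-4}\big).
\]
Hence, when $k=3$, the conjecture \eqref{conj} holds for $r\leq56/9$ and for $r\geq88/9$.
\end{theorem}

At the critical exponent this reads $K_{3,8}(N)^8\ll N^{4/9+\epsilon}$. The full conjecture remains open, and the number $56/9$ has no significance beyond our proof.

\subsection{Overview of the approach: Sieving the chords}

Split $E\ba$ into residue classes modulo a prime $q$, and let $g$ be the square of the resulting square function. The $L^4$ square function estimate over $\F_q$ reduces the problem to bounding the set where $g$ is large. This step is modelled on the high-low method \cite{GMW,GLY,LY}, with an average over many primes in place of a sequence of scales. On its own it gives $r=6$.

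The nonzero frequencies of $g$ are \emph{chords} $\gamma(n)-\gamma(n')$. Modulo a prime $p$, the chords of a parabola fill almost all of $\F_p^2$. When $k\geq3$ they miss a positive proportion of it. This yields a reproducing formula, which expresses $g(\bx)$ through the values of $g$ at the other points of the coset $\bx+p^{-1}\Z^2$. A peak of $g$ thus forces $g$ to oscillate on one coset for each prime, and there is not enough $L^2$ mass for all of these oscillations. The idea of detecting a thin set in this way comes from the square sieve of Heath-Brown \cite{HB} and its polynomial version \cite{Bon}. Chords divisible by a prime also appear in \cite{LW}, where they are studied by additive combinatorics.

The difficulty is that many peaks may lie in one coset and share its oscillation. Bounds on the size of the reproducing kernel then give back exactly $r=6$. We choose $p$ somewhat larger than the height of the peaks, so that positivity limits the number of peaks in a coset. We then show that translates of the kernel behave like independent random variables, so that several peaks force more oscillation than one. The use of a higher moment to treat a small set against a large one is familiar from Karatsuba's work on double character sums \cite{Kar}. The independence is an estimate for sums of products of trace functions, in the spirit of \cite{FKM2,FKMS}.

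\subsection{Outline of the paper}

Section~\ref{sec:setup} collects elementary facts on square functions modulo primes and states the main theorem, a level set estimate. Section~\ref{sec:prop} proves the main proposition, given the properties of the kernel. Section~\ref{sec:proof} deduces the main theorem and Theorem~\ref{thm:sub}, and Section~\ref{sec:cubic} proves Theorem~\ref{thm:super}. The kernel is constructed in Section~\ref{sec:geometry}.

\section{Set-up modulo primes}\label{sec:setup}

Fix $k\geq3$. All constants may depend on $k$. Since $|E\ba|^2\leq(2N+1)\|\ba\|_2^2$, we may assume that $N$ is large. Put $L:=\log N$, and write $A\lessapprox B$ when $A\leq CL^CB$ for some constant $C$. Norms and integrals on $\T^2$ refer to the probability Haar measure, and $|\cdot|$ denotes either measure or cardinality. We write $e_p(t):=e(t/p)$.

\subsection{Averages over primes}

Let $\Delta(U):=(U+1)^k-U^k$, and let $\Omega$ be the splitting field of $\Delta(U)-v$ over $\Q(v)$. The algebraic closure of $\Q$ in $\Omega$ is a number field $\Omega_0$. Let $\cP$ be the set of primes that split completely in $\Omega_0$ and are sufficiently large in terms of $k$. By the Chebotarev density theorem there is a constant $P_0\geq2$ such that $|\cP\cap(P,2P]|\gg P/\log P$ for $P\geq P_0$. We write $\av_{p\sim P}$ for the average over $\cP\cap(P,2P]$.

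For a function $F$ on $\T^2$ and a prime $p$, put
\[
A_pF(\bx):=p^{-2}\sum_{y\in\F_p^2}F(\bx+y/p).
\]
This is the Fourier projection onto the frequencies in $p\Z^2$.

\begin{lemma}\label{lem:sieve}
If $F$ is a Lipschitz function on $\T^2$ and $P\geq P_0$, then
\[
\av_{p\sim P}\Big\|A_pF-\int F\Big\|_2^2\ll\frac LP\|F\|_2^2+N^{-20k}\|\nabla F\|_2^2 .
\]
The last term may be omitted if $\widehat F$ is supported in $|\xi|\leq N^{10k}$.
\end{lemma}

\begin{proof}
The left side equals $\sum_{\xi\neq0}|\widehat F(\xi)|^2\,\av_{p\sim P}1_{p\mid\xi}$. If $0<|\xi|\leq N^{10k}$, then $\xi$ has $O(L/\log P)$ prime divisors exceeding $P$, so the average is $O(L/P)$. The remaining frequencies contribute at most $N^{-20k}\|\nabla F\|_2^2$.
\end{proof}

\subsection{Square functions}

A \emph{density} is a finite sum $g=\sum_j|E\ba^{(j)}|^2$ with $\int g=1$. Every density satisfies $0\leq g\leq3N$. The frequencies of $g-1$ are chords $\gamma(n)-\gamma(n')$ with $n\neq n'$ and $|n|,|n'|\leq N$.

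For $f=E\ba$ and $c\in\F_p$, let $f_c$ be the part of $f$ with $n\equiv c\pmod p$. Then
\[
A_p|f|^2=\sum_{c\in\F_p}|f_c|^2 ,
\]
so $A_p$ maps densities to densities. For $u\neq0$ we have
\begin{equation}\label{chord}
\gamma(n+u)-\gamma(n)=\big(u,\,u^k\Delta(n/u)\big).
\end{equation}
Hence a nonzero vector has at most $k-1$ representations as a chord, over $\Z$ and also over $\F_p$ when $p>k$.

\begin{lemma}\label{lem:local}
Let $g$ be a density and $p>k$ a prime. At every $\bx\in\T^2$ we have
\begin{enumerate}[\rm(i)]
\item $g\leq pA_pg$;
\item $A_p(g^2)\leq k(A_pg)^2$;
\item $\sum_{y\in X}g(\bx+y/p)\leq(p+kp^{1/2}|X|)\,A_pg(\bx)$ for every $X\subset\F_p^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By linearity in (i) and (iii), and by Minkowski's inequality in (ii), it suffices to treat $g=|f|^2$ with $f=E\ba$. We have $f(\bx+y/p)=\sum_cf_c(\bx)e_p(\gamma(c)\cdot y)$. Part (i) is the Cauchy--Schwarz inequality. For (ii), orthogonality gives
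\[
A_p|f|^4=\sum_{\xi\in\F_p^2}\Big|\sum_{\gamma(c)-\gamma(c')=\xi}f_c\overline{f_{c'}}\Big|^2 .
\]
The term $\xi=0$ equals $(A_p|f|^2)^2$, and the other terms total at most $k-1$ times this. For (iii), the Gram matrix of the vectors $(e_p(\gamma(c)\cdot y))_{c}$, $y\in X$, has diagonal entries $p$. Its other entries have modulus at most $kp^{1/2}$ by Weil's bound, so its norm is at most $p+kp^{1/2}|X|$.
\end{proof}

Part (ii) is the residue field analogue of the square function estimate in \cite{BBH}. The level sets of $A_pg$ are unions of cosets of $p^{-1}\Z^2$, so (ii) implies that
\begin{equation}\label{highlow}
\int_{\{A_pg\geq t\}}g^2\leq k\int_{\{A_pg\geq t\}}(A_pg)^2\leq4k\|A_pg-1\|_2^2\qquad(t\geq2).
\end{equation}

\begin{lemma}\label{lem:tail}
Let $g$ be a density and $\sigma:=\|g-1\|_2$. Then $|\{g\geq t\}|\ll L\sigma^2t^{-3}$ for $t\geq2$.
\end{lemma}

\begin{proof}
If $t<4P_0$, use Chebyshev's inequality. Otherwise let $p\in\cP\cap(t/4,t/2]$. By Lemma~\ref{lem:local}(i), we have $A_pg\geq2$ wherever $g\geq t$. Thus \eqref{highlow} gives $t^2|\{g\geq t\}|\leq4k\|A_pg-1\|_2^2$. Average over $p$ and apply Lemma~\ref{lem:sieve} to $g-1$.
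\end{proof}

Taking $g=|E\ba|^2$ in Lemma~\ref{lem:tail} recovers the sixth moment estimate. Everything so far also holds for the parabola.

\subsection{Statement of the main theorem}

\begin{theorem}\label{thm:main}
Let $k\geq3$ and $\|\ba\|_2=1$. For all $\lambda>0$ we have
\[
|\{\bx\in\T^2:|E\ba(\bx)|\geq\lambda\}|\lessapprox\lambda^{-56/9}.
\]
\end{theorem}

\begin{remark}
Let $S\subset[-N,N]$ be a set of integers. Applying Theorem~\ref{thm:sub} to the indicator function of $S$ shows that the system
\[
\sum_{i=1}^4(n_i-n_i')=\sum_{i=1}^4\big(n_i^k-(n_i')^k\big)=0
\]
has $\lessapprox|S|^{5-1/9}$ solutions in $S$. For $k=2$, every arithmetic progression has $\gg|S|^5$ solutions.
\end{remark}

\section{The main proposition}\label{sec:prop}

We improve Lemma~\ref{lem:tail} by a power when the level is high and the variance is small.

\begin{proposition}\label{prop:main}
Let $g$ be a density and $\sigma:=\|g-1\|_2$. For $m\geq2$ we have
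\[
|\{g\geq m\}|\lessapprox\sigma^2m^{-3}\big(m^{-1/5}+\sigma^{1/2}\big).
\]
\end{proposition}

The hypothesis $k\geq3$ enters only through the next lemma, which is proved in Section~\ref{sec:geometry}.

\begin{lemma}\label{lem:kernel}
For each $p\in\cP$ there is a function $\kappa:\F_p^2\to\R$ with the following properties.
\begin{enumerate}[\rm(a)]
\item The function $\beta(\xi):=p^{-1}\sum_y\kappa(y)e_p(-\xi\cdot y)$ satisfies $\beta(0)=0$, and $\beta(\gamma(c)-\gamma(c'))=1$ for all distinct $c,c'\in\F_p$.
\item We have $|\kappa|\leq C_0$, where $C_0$ depends only on $k$.
\item For every $X\subset\F_p^2$,
\[
\sum_{y\in\F_p^2}\Big|\sum_{x\in X}\kappa(x-y)\Big|^4\ll p^2|X|^2+p^{3/2}|X|^4 .
\]
\end{enumerate}
\end{lemma}

Define $T_pF(\bx):=p^{-1}\sum_y\kappa(y)F(\bx-y/p)$. This operator has Fourier multiplier $\beta(\xi\bmod p)$. By (a), every density satisfies the reproducing formula
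\begin{equation}\label{reproduce}
g=A_pg+T_p(g-1).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We may assume that $m\leq3N$ and $\sigma>0$. Put
\[
G:=g-1,\qquad R:=\min\{m^{2/5},\,\sigma^{-1}L^{-2}\},\qquad P:=mR.
\]
It suffices to prove that
\begin{equation}\label{goal}
|\{g\geq m\}|\lessapprox\sigma^2m^{-3}R^{-1/2}.
\end{equation}
For bounded $R$ this is Lemma~\ref{lem:tail}. We therefore assume that $R$, and hence $m$, exceeds a large constant. In what follows $p$ ranges over $\cP\cap(P,2P]$.

\smallskip
\emph{Step 1: Cosets on which $g$ has large mean.} By \eqref{highlow} and Lemma~\ref{lem:sieve},
\begin{equation}\label{largemean}
\av_{p\sim P}|\{g\geq m,\ A_pg\geq2\}|\leq4km^{-2}\,\av_{p\sim P}\|A_pG\|_2^2\lessapprox\sigma^2m^{-3}R^{-1}.
\end{equation}

\emph{Step 2: Decomposition by height.} Let $t$ run over the powers of two with $1\leq t\leq6N$. There are at most $2L$ of them. Put
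\[
G_1:=\min\{G,1\},\qquad G_t:=\min\{G,t\}-\min\{G,t/2\}\quad(t\geq2).
\]
Then $G=\sum_tG_t$. Since $G\geq-1$, we have $|G_t|\leq\min\{t,|G|\}$ for every $t$. When $t\geq2$, the function $G_t$ vanishes unless $g>1+t/2$. Lemma~\ref{lem:tail} thus gives $\|G_t\|_2^2\lessapprox\sigma^2/t$, and this bound is trivial for $t=1$. The gradient of $|G_t|$ is at most $|\nabla G|$ in size almost everywhere, and $\|\nabla G\|_2\ll N^k\sigma$. As $tP\ll N^3$, Lemma~\ref{lem:sieve} yields
\begin{equation}\label{variance}
\av_{p\sim P}\int\big(A_p|G_t|-\|G_t\|_1\big)^2\lessapprox\frac{\sigma^2}{tP}.
\end{equation}

Put $\mu:=m/(4L)$ and
\[
V_{p,t}:=\{g\geq m,\ A_pg<2,\ T_pG_t\geq\mu\}.
\]
Where $g\geq m$ and $A_pg<2$, the formula \eqref{reproduce} gives $T_pG\geq m/2$. Hence
\begin{equation}\label{cover}
\{g\geq m,\ A_pg<2\}\subset\bigcup_tV_{p,t}.
\end{equation}

\emph{Step 3: Counting the peaks in one coset.} Fix $p$, $t$ and $\bx$, and set
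\[
X:=\{x\in\F_p^2:\bx+x/p\in V_{p,t}\},\qquad h:=A_p|G_t|(\bx),\qquad\eta:=ph/\mu .
\]
Suppose that $X$ is not empty. We claim that
\begin{equation}\label{claim}
h\geq2\|G_t\|_1\qquad\text{and}\qquad|X|\lessapprox R^{1/2}(t\eta^3)^{2/3}.
\end{equation}

By Lemma~\ref{lem:kernel}(b), we have $|T_pG_t|\leq C_0ph$ throughout the coset. So $\eta\geq1/C_0$. Since $N$ is large, it follows that
\[
h\geq\frac{\mu}{C_0p}\geq\frac1{8C_0LR}\geq\frac{L\sigma}{8C_0}\geq2\sigma\geq2\|G_t\|_1,
\]
which is the first assertion.

For the second, note that $A_pg(\bx)<2$. Lemma~\ref{lem:local}(iii) gives $m|X|\leq2p+2kp^{1/2}|X|$. Since $p\leq2m^{7/5}$ and $m$ is large, we have $2kp^{1/2}\leq m/2$, and therefore
\begin{equation}\label{trace}
|X|\leq4p/m\leq8R.
\end{equation}
Next, summing the inequality $T_pG_t\geq\mu$ over the points of $X$ gives
\[
\mu|X|\leq\frac1p\sum_{y\in\F_p^2}G_t(\bx+y/p)\sum_{x\in X}\kappa(x-y).
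\]
We have $\sum_y|G_t(\bx+y/p)|^{4/3}\leq t^{1/3}p^2h$. By H\"older's inequality and Lemma~\ref{lem:kernel}(c),
\[
\mu^4|X|^4\ll tp^2h^3\big(p^2|X|^2+p^{3/2}|X|^4\big).
\]
Substituting $h=\eta\mu/p$, we obtain
\[
\mu\ll t\eta^3\big(p|X|^{-2}+p^{1/2}\big).
\]
If the first term in the bracket is the larger, then $|X|\lessapprox R^{1/2}(t\eta^3)^{1/2}$. This implies the claim, because $t\eta^3\gg1$. If the second term is the larger, then
\[
R^{3/4}\leq(m/R)^{1/2}=mP^{-1/2}\lessapprox t\eta^3 .
\]
In this case $R\lessapprox R^{1/2}(t\eta^3)^{2/3}$, and the claim follows from \eqref{trace}.

\smallskip
\emph{Step 4: Averaging over the primes.} We have $A_p1_{V_{p,t}}(\bx)=|X|/p^2$. So \eqref{claim} gives
\[
A_p1_{V_{p,t}}\lessapprox R^{1/2}t^{2/3}m^{-2}\big(A_p|G_t|-\|G_t\|_1\big)^2
\]
at every point of $\T^2$, the case of empty $X$ being trivial. Integrating and using \eqref{variance}, we find that
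\[
\av_{p\sim P}|V_{p,t}|\lessapprox R^{1/2}t^{2/3}m^{-2}\frac{\sigma^2}{tmR}=t^{-1/3}\sigma^2m^{-3}R^{-1/2}.
\]
Summing over $t$ and combining this with \eqref{largemean} and \eqref{cover} proves \eqref{goal}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:sub}}\label{sec:proof}

Let $\|\ba\|_2=1$, so that $g_0:=|E\ba|^2$ is a density. Each nonzero chord has at most $k-1$ representations, whence $\|g_0-1\|_2^2\leq k-1$. We may assume that $\lambda$ is large. Put
\[
Q:=\lambda^{8/9},\qquad m:=\frac{\lambda^2}{2Q}=\tfrac12\lambda^{10/9}.
\]
By Lemma~\ref{lem:sieve}, there is a prime $q\in\cP\cap(Q,2Q]$ for which the density $g:=A_qg_0$ satisfies
\[
\sigma^2:=\|g-1\|_2^2\ll L/Q.
\]

By Lemma~\ref{lem:local}(i), we have $g\geq m$ wherever $|E\ba|\geq\lambda$. Apply the first inequality of \eqref{highlow} to $g_0$, and then apply Proposition~\ref{prop:main} to $g$ at the levels $m,2m,4m,\dots$. This gives
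\[
\lambda^4|\{|E\ba|\geq\lambda\}|\leq\int_{\{g\geq m\}}g_0^2\leq k\int_{\{g\geq m\}}g^2\lessapprox\sigma^2m^{-1}\big(m^{-1/5}+\sigma^{1/2}\big).
\]
Here $\sigma^2m^{-1}\lessapprox\lambda^{-2}$, while both $m^{-1/5}$ and $\sigma^{1/2}$ are $\lessapprox\lambda^{-2/9}$. This proves Theorem~\ref{thm:main}.

There are $O(L)$ dyadic values of $\lambda$ between $1$ and $(3N)^{1/2}$. Summing over them gives $\int|E\ba|^{56/9}\lessapprox1$, and Theorem~\ref{thm:sub} follows by H\"older's inequality. \qed

\section{Large values on the cubic curve}\label{sec:cubic}

In this section $k=3$. We show that the level set bound predicted by \eqref{conj} holds above the height $N^{1/4}L$. The arithmetic input is the divisor bound applied to a second order difference, as in \cite{HW,LW}.

\begin{proposition}\label{prop:large}
If $\|\ba\|_2=1$ and $\lambda\geq N^{1/4}L$, then $|\{|E\ba|\geq\lambda\}|\ll_\epsilon N^\epsilon\lambda^{-8}$.
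\end{proposition}

\begin{proof}
After splitting $\ba$ in two and reflecting one part, we may assume instead that $\ba$ is supported in $[0,N]$, that $\|\ba\|_2\leq1$, and that $\lambda\geq N^{1/4}L/2$. Write
\[
|E\ba(\bx)|^2=\|\ba\|_2^2+\sum_{0<|u|\leq N}F_u(x_2)e(ux_1),\qquad
F_u(x_2):=\sum_na_{n+u}\overline{a_n}\,e\big(((n+u)^3-n^3)x_2\big).
\]
The frequencies of $F_u$ indexed by $n$ and $n'$ differ by
\begin{equation}\label{sod}
3u(n-n')(n+n'+u).
\end{equation}
The numbers $n$, $n'$, $n+u$, $n'+u$ are nonnegative and not all zero, so the last factor is positive. Hence $w(u):=\|F_u\|_2^2=\sum_n|a_{n+u}a_n|^2$, and $\sum_uw(u)\leq1$.

Put all $u$ with $w(u)\leq1/N$ in one class, and sort the others by the dyadic size of $w(u)$. This gives at most $2L$ classes $\cH$, each satisfying
\begin{equation}\label{class}
|\cH|\leq2N,\qquad|\cH|\sum_{u\in\cH}w(u)^2\leq2.
\end{equation}
For each class put
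\[
\Phi(\bx):=\sum_{u\in\cH}F_u(x_2)e(ux_1),\qquad\Theta(x_2):=\int_\T|\Phi(\bx)|^2\,dx_1=\sum_{u\in\cH}|F_u(x_2)|^2 .
\]
A nonzero integer has $O_\epsilon(N^\epsilon)$ representations in the form \eqref{sod}. By the Cauchy--Schwarz inequality,
\begin{equation}\label{theta}
\Big\|\Theta-\int\Theta\Big\|_2^2\ll_\epsilon N^\epsilon\sum_{u\in\cH}w(u)^2 .
\end{equation}

Wherever $|E\ba|\geq\lambda$, some class has $|\Phi|\geq\mu:=\lambda^2/(4L)$. Note that $\mu^2\geq4N$ and $|\Phi|^2\leq|\cH|\Theta$. Thus $|\Phi|\geq\mu$ forces $\Theta\geq2$, whereas $\int\Theta\leq1$. By \eqref{class} and \eqref{theta},
\[
\mu^4|\{|\Phi|\geq\mu\}|\leq|\cH|\int_{\{\Theta\geq2\}}\Theta^2\leq4|\cH|\,\Big\|\Theta-\int\Theta\Big\|_2^2\ll_\epsilon N^\epsilon .
\]
Summing over the classes completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $\|\ba\|_2=1$ and decompose $\int|E\ba|^r$ dyadically. By Theorem~\ref{thm:main}, the levels $\lambda\leq N^{1/4}L$ contribute $O(N^{(r-56/9)/4+\epsilon})$. By Proposition~\ref{prop:large}, the levels $N^{1/4}L\leq\lambda\leq(3N)^{1/2}$ contribute $O(N^{(r-8)/4+\epsilon}+N^{(r-8)/2+\epsilon})$. This is the stated bound. Finally, $r/4-14/9\leq r/2-4$ exactly when $r\geq88/9$.
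\end{proof}

\section{The geometry of chords over finite fields}\label{sec:geometry}

It remains to prove Lemma~\ref{lem:kernel}.

\subsection{Facts about trace functions}

All sheaves below are middle-extension $\overline\Q_\ell$-sheaves on the affine line in characteristic $p\neq\ell$. The \emph{conductor} of a sheaf is the sum of its rank, its number of singularities and its Swan conductors. A \emph{Fourier sheaf} is one which geometrically has no Artin--Schreier sheaf $\mathcal L_{e_p(sx)}$, $s\in\overline\F_p$, as a subsheaf or quotient. We use the following results of Deligne \cite{Del} and Laumon \cite{Lau}. For the first three see \cite[\S\S7.3--7.4]{Katz} and \cite[\S8]{FKM1}, and for the last see \cite[Proposition~1.1]{FKM2}.

\begin{enumerate}[(F1)]
\item The normalized Fourier transform $\widehat\cF$ of a Fourier sheaf $\cF$ is a Fourier sheaf, with conductor bounded in terms of that of $\cF$. The transform preserves geometric irreducibility and purity of weight $0$. Over $\F_p$, its trace function is $t_{\widehat\cF}(y)=-p^{-1/2}\sum_xt_\cF(x)e_p(xy)$.
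\item If a Fourier sheaf $\cF$ is everywhere tame and is lisse at $0$, then $\widehat\cF$ is lisse away from $0$ and all its slopes at $\infty$ equal $1$.
\item If all slopes of $\cF$ at $\infty$ equal $k>1$, then $\widehat\cF$ is lisse on $\mathbb A^1$, and its rank is at least $k-1$ times that of $\cF$.
\item A sheaf which is pure of weight $0$ is geometrically semisimple. If it is also lisse on $\mathbb A^1_{\F_p}$ and has no nonzero geometric invariants, then $\sum_xt_\cF(x)\ll p^{1/2}$, with a constant depending only on the conductor.
\end{enumerate}

\subsection{Independence of affine pullbacks}

The next lemma is a variant of the Goursat--Kolchin--Ribet criterion \cite[\S1.8]{Katz} which avoids computing the monodromy group. Compare \cite[\S3]{FKMS}. An \emph{affine map} will mean an automorphism of $\mathbb A^1$ over $\overline\F_p$.

\begin{lemma}\label{lem:independence}
Let $\cF$ be a semisimple lisse sheaf on $\mathbb A^1$ over $\overline\F_p$, of conductor at most $c$ and with no constituent of rank one. Suppose that $p$ is large in terms of $c$. Then there is a set $\Sigma$ of $O_c(1)$ affine maps with the following property. If $\alpha_1,\dots,\alpha_4$ are affine maps and $\alpha_1\alpha_j^{-1}\notin\Sigma$ for $j=2,3,4$, then $\alpha_1^*\cF\otimes\dots\otimes\alpha_4^*\cF$ has no nonzero invariants.
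\end{lemma}

\begin{proof}
Let $\Pi$ be the fundamental group of $\mathbb A^1$ over $\overline\F_p$. It has no nontrivial finite quotient of order prime to $p$. In particular, it acts trivially on any set with fewer than $p$ elements.

Consider a semisimple lisse sheaf of rank at most $4c$. Its monodromy group is reductive. The group $\Pi$ permutes the simple (nonabelian) ideals of the Lie algebra, and so preserves each of them. Each simple ideal is therefore an irreducible lisse sheaf of rank at least $3$, contained in the endomorphism sheaf. We call these the \emph{simple pieces} of the sheaf. The sheaf $\cF$ has $O_c(1)$ simple pieces, each of conductor $O_c(1)$.

\smallskip
\emph{An irreducible lisse sheaf $W$ of rank $n$, with $2\leq n\leq c$, has a simple piece.} Otherwise the identity component of its monodromy group is a torus. The group $\Pi$ permutes the weight spaces of this torus, hence preserves them, so the torus acts by scalars. The image of $\Pi$ in $\mathrm{PGL}_n$ is then finite. By Jordan's theorem, its preimage $H$ in $\mathrm{SL}_n$ has a normal abelian subgroup of index $O_c(1)$, which we may take to contain the scalars of $H$. The quotient is a quotient of $\Pi$ of order less than $p$, so it is trivial. Thus $H$ is abelian, contradicting irreducibility.

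\smallskip
\emph{If $\cA$ is a simple piece of $\cF$, then $\alpha^*\cA\cong\cA$ for only $O_c(1)$ affine maps $\alpha$.} Suppose first that such an $\alpha$ is a nontrivial translation. Then $\widehat\cA\otimes\mathcal L_{e_p(sx)}\cong\widehat\cA$ for some $s\neq0$. Taking determinants shows that $p$ divides the rank of $\widehat\cA$. This is impossible, since by (F1) the rank is positive and $O_c(1)$. So the linear coefficient embeds the stabilizer of $\cA$ in $\overline\F_p^{\,\times}$. An element of order $n>1$ in the stabilizer is a rotation, say about $0$. As $\cA$ is irreducible, it descends on $\mathbb G_m$ along the cyclic cover $x\mapsto x^n$. Hence $n$ divides the Swan conductor of $\cA$ at $\infty$. This Swan conductor is positive, because a tame lisse sheaf on $\mathbb A^1$ is constant. So $n=O_c(1)$, and the stabilizer has bounded order.

\smallskip
Let $\Sigma$ be the set of $\alpha$ such that $\alpha^*\cA\cong\cA'$ for some simple pieces $\cA,\cA'$ of $\cF$. It is a union of $O_c(1)$ cosets of stabilizers, so $|\Sigma|=O_c(1)$. Let $\alpha_1,\dots,\alpha_4$ be as in the statement, and let $\mathfrak g$ be the Lie algebra of the monodromy group of $\bigoplus_i\alpha_i^*\cF$. If a simple ideal $\mathfrak s\subset\mathfrak g$ acts nontrivially on $\alpha_i^*\cF$, then it maps isomorphically and $\Pi$-equivariantly onto a simple piece of $\alpha_i^*\cF$. By the choice of $\Sigma$, no simple ideal acts nontrivially on both $\alpha_1^*\cF$ and some $\alpha_j^*\cF$ with $j\neq1$.

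Now let $W$ be an irreducible summand of $\alpha_1^*\cF$. Since $W$ has a simple piece, some simple ideal $\mathfrak s\subset\mathfrak g$ acts nontrivially on it. The subspace of $W$ annihilated by $\mathfrak s$ is $\Pi$-stable, hence zero. As $\mathfrak s$ annihilates the other three factors, it annihilates no nonzero vector in $W\otimes\alpha_2^*\cF\otimes\alpha_3^*\cF\otimes\alpha_4^*\cF$. This space therefore has no nonzero invariants.
\end{proof}

\subsection{The proof of Lemma~\ref{lem:kernel}}

The group $\Gamma:=\mathrm{Gal}(\Omega/\Omega_0(v))$ acts transitively on the $k-1$ roots of $\Delta(U)-v$. Since $k-1\geq2$, a proportion $\delta>0$ of its elements fix no root. Let $p\in\cP$. Because $p$ is large and splits completely in $\Omega_0$, the Galois groups of $\Delta(U)-v$ over $\F_p(v)$ and over $\overline\F_p(v)$ both equal $\Gamma$. The corresponding cover is tame, and it is unramified outside $\infty$ and the critical values of $\Delta$. These critical values are nonzero. Indeed, if $\Delta'(z)=0$, then $(z+1)^{k-1}=z^{k-1}$, so $z\neq0$ and $\Delta(z)=z^{k-1}$.

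Let $\nu$ be the indicator function of $\F_p\setminus\Delta(\F_p)$. If $v$ is not a critical value, then $\nu(v)=1$ exactly when the Frobenius class at $v$ fixes no root. Expanding this class function in characters gives
\begin{equation}\label{characters}
\nu(v)=\delta+\sum_{\rho\neq1}c_\rho\,t_{\mathcal B_\rho}(v)+\nu_0(v).
\end{equation}
Here $\rho$ runs over the nontrivial irreducible representations of $\Gamma$, and $\mathcal B_\rho$ is the associated sheaf. The coefficients $c_\rho$ are bounded, and $\nu_0$ is bounded and supported on the critical values. Each $\mathcal B_\rho$ is a tame, geometrically irreducible Fourier sheaf of weight $0$ and bounded conductor, lisse at $0$. By the Chebotarev theorem for function fields, the mean $\bar\nu$ of $\nu$ is $\delta+O(p^{-1/2})$, so $\bar\nu\gg1$.

\smallskip
\emph{Definition of $\kappa$ and proof of} (a). Put $\beta(0,\xi_2):=0$, and
\[
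\beta(\xi_1,\xi_2):=1-\bar\nu^{-1}\nu(\xi_2/\xi_1^k)\quad(\xi_1\neq0),\qquad\kappa(y):=p^{-1}\sum_{\xi\in\F_p^2}\beta(\xi)e_p(\xi\cdot y).
\]
By \eqref{chord}, a vector with $\xi_1\neq0$ is a chord if and only if $\nu(\xi_2/\xi_1^k)=0$. So (a) holds by Fourier inversion. The set of chords is symmetric about the origin, so $\beta$ is even and $\kappa$ is real.

\smallskip
\emph{Proof of} (b). Substituting $\xi=(u,u^kv)$ gives
\begin{equation}\label{kappa}
\kappa(a,b)=p^{-1}\sum_{u\neq0}e_p(au)\sum_{v\in\F_p}\big(1-\bar\nu^{-1}\nu(v)\big)e_p(bu^kv).
\end{equation}
In particular $\kappa(a,0)=0$. For $b\neq0$, let $\mathcal M_{\rho,b}$ be the middle extension of the pullback of $\widehat{\mathcal B}_\rho$ under $u\mapsto bu^k$. By (F2), all its slopes at $\infty$ equal $k$, so it is a Fourier sheaf. Let $\cK_{\rho,b}$ be its Fourier transform, which is pure of weight $0$ and has bounded conductor. Apply (F1) and (F3) to each geometric constituent of $\mathcal M_{\rho,b}$. We find that $\cK_{\rho,b}$ is lisse on $\mathbb A^1$, and that each of its geometric constituents has rank at least $k-1\geq2$.

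Insert \eqref{characters} into \eqref{kappa}. The constant terms vanish on summing over $v$. The term $\nu_0$ contributes $O(p^{-1/2})$ by Weil's bound, since the critical values are nonzero. Restoring the point $u=0$ in the remaining terms costs $O(p^{-1/2})$. Therefore
\begin{equation}\label{kappatrace}
\kappa(a,b)=-\bar\nu^{-1}\sum_{\rho\neq1}c_\rho\,t_{\cK_{\rho,b}}(a)+O(p^{-1/2})\qquad(b\neq0),
\end{equation}
which proves (b).

\smallskip
\emph{Proof of} (c). Let $x_i=(a_i,b_i)\in\F_p^2$ for $1\leq i\leq4$, and suppose that $x_1\notin\{x_2,x_3,x_4\}$. We claim that
\begin{equation}\label{correlation}
\sum_{b\in\F_p}\sum_{a\in\F_p}\prod_{i=1}^4\kappa(a-a_i,b-b_i)\ll p^{3/2}.
\end{equation}
Let $\Sigma$ be the set given by Lemma~\ref{lem:independence} for $\cF:=\bigoplus_{\rho\neq1}\cK_{\rho,1}$. For $b\notin\{b_1,\dots,b_4\}$, choose $z_i\in\overline\F_p$ with $z_i^k=b-b_i$, and put $\alpha_i(a):=(a-a_i)/z_i$. The substitution $u\mapsto u/z_i$ shows that the pullback of $\cK_{\rho,b-b_i}$ under $a\mapsto a-a_i$ is geometrically isomorphic to $\alpha_i^*\cK_{\rho,1}$.

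For $j\neq1$ we have $\alpha_1\alpha_j^{-1}(w)=(z_jw+a_j-a_1)/z_1$. If this equals a given map $w\mapsto sw+s'$ in $\Sigma$, then
\[
b-b_j=s^k(b-b_1)\qquad\text{and}\qquad(a_j-a_1)^k=(s')^k(b-b_1).
\]
If $b_j\neq b_1$, the first equation has at most one solution $b$. If $a_j\neq a_1$, the second has at most one. Hence, for all but $O(1)$ values of $b$, Lemma~\ref{lem:independence} shows that none of the sheaves $\bigotimes_i\alpha_i^*\cK_{\rho_i,1}$ has nonzero geometric invariants. For these $b$, the inner sum in \eqref{correlation} is $O(p^{1/2})$ by \eqref{kappatrace} and (F4). Each remaining $b$ contributes $O(p)$ by (b). This proves \eqref{correlation}.

Finally, replace $X$ and $y$ by their negatives in (c), and expand the fourth power. At most $3|X|^2$ quadruples have every entry repeated, and each of these contributes $O(p^2)$. Every other quadruple contributes $O(p^{3/2})$ by \eqref{correlation}. \qed

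\begin{remark}
For $k=2$ the polynomial $\Delta$ is a bijection of $\F_p$, so $\nu=0$ and the construction fails, as it must. For a general polynomial $\phi$ of degree at least $3$, Sections~\ref{sec:setup}--\ref{sec:proof} apply to $(T,\phi(T))$ once Lemma~\ref{lem:kernel} is known for that curve. Our proof of the lemma uses the homogeneity in \eqref{chord}, and we have not established it for general $\phi$.
\end{remark}

\end{document}
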